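# The Harnack inequality for forward–backward and kinetic equations: a necessary and sufficient condition

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider $b(x)\cdot\nabla_yu=\operatorname{div}_x(\lambda(x)A(x,y)\nabla_xu)$, where $A$ is measurable and uniformly elliptic, $\lambda$ is an $A_2$ weight, and $b$ is any vector field that is locally in $H^{-1}$. This includes the mixed type equations $\mu(x)u_t=\operatorname{div}(\lambda A\nabla u)$ with $\mu$ of arbitrary sign, and kinetic Fokker–Planck equations with arbitrary transport velocity. We prove that a scale-invariant Harnack inequality holds if and only if the scaled $H^{-1}$ norms of $b$ on balls are doubling and reverse doubling. Under this condition solutions are Hölder continuous. No assumption is made on an interface.

## 1. Introduction

We study
$$b(x)\cdot\nabla_y u=\operatorname{div}\big(\lambda(x)A(x,y)\nabla u\big)+\lambda(x)\,a(x,y)\cdot\nabla u,\qquad x\in\mathbb R^n,\ y\in\mathbb R^m. \tag{1}$$
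Here $\nabla$ and $\operatorname{div}$ without a subscript act in $x$. For $m=1$ we write $b=\mu$ and $y=t$; the equation is then forward parabolic where $\mu>0$ and backward parabolic where $\mu<0$. For $b=(1,\mathbf c(x))$ it is a kinetic equation with velocity variable $x$.

### Previous results

*Positive $\mu$.* Moser's Harnack inequality [M] was extended to weighted equations by Chiarenza–Serapioni [CS] and Gutiérrez–Wheeden [GW]. Necessary and sufficient conditions go back to Grigor'yan [G] and Saloff-Coste [SC]; see Barlow–Murugan [BM] for time changes. This theory requires $\mu$ to be a positive measure.

*Sign-changing $\mu$.* Paronetto [P1] stated a Harnack inequality under weight conditions on $(|\mu|,\lambda)$ and conditions (H.4), (H.5) on the interface. He left open whether the interface condition is sharp. We show in §7.4 that this inequality, as stated in the arXiv version, is false in that generality. The later paper [P2] concerns nonnegative coefficients $\mu(x,t)$.

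*Kinetic equations.* For $\mathbf c(x)=x$, Hölder continuity is due to Wang–Zhang [WZ] and the Harnack inequality to Golse–Imbert–Mouhot–Vasseur [GIMV]. Nyström [N] recently treated $A_2$ weights. For nonlinear $\mathbf c$, Zhu [Z] proved Hölder continuity when $\mathbf c\in C^1$ and $D\mathbf c$ is invertible. Dietert–Hirsch [DH] proved local boundedness and a weak Harnack inequality for rough evolution equations built on smooth hypoelliptic vector fields.

To my knowledge, no necessary and sufficient condition was known for sign-changing or vector-valued $b$.

### Setting

Let $\lambda\in A_2(\mathbb R^n)$ and $d\lambda=\lambda\,dx$. Lebesgue and Sobolev norms are taken with respect to $d\lambda$, $dy$ or $d\lambda\,dy$, and $|V|$ is the $d\lambda\,dy$ measure of $V$. An unmarked norm is the $L^2(d\lambda)$ norm. Suprema and infima are essential. We write $f_B$ for the $\lambda$-mean of $f$ on a ball $B$, and $[f]_B=((|f|^2)_B)^{1/2}$. The space $H^1_0(B)$ has norm $\|\nabla\phi\|$ and dual $H^{-1}(B)$.

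We assume that $b$ is an $\mathbb R^m$-valued distribution lying in $H^{-1}(B)$ for every ball $B$. When working over a ball of radius $r$, we assume that $A,a$ are measurable and
$$A\zeta\cdot\zeta\ge\Lambda^{-1}|\zeta|^2,\qquad |A|\le\Lambda,\qquad |a|\le\Lambda/r .$$
The matrix $A$ need not be symmetric. A *solution* in $B\times U$ is a function $u\in L^2_{loc}(U;H^1_{loc}(B))$ with
$$\iint(A\nabla u\cdot\nabla\varphi-\varphi\,a\cdot\nabla u)\,d\lambda\,dy=\int\langle b,u\nabla_y\varphi\rangle\,dy\qquad\text{for all }\varphi\in C_c^\infty(B\times U).$$
The *model equation* is (1) with $A=I$ and $a=0$.

**Definition.** The equation satisfies the *Harnack inequality over $B$ with constant $H\ge2$* if there are an open ellipsoid $E\subset\mathbb R^m$ centred at $0$ and a vector $e\in\frac12E$ such that every solution $u\ge0$ in $B\times E$ satisfies
$$\sup_{\frac12B\times H^{-1}E}u\le H\inf_{\frac12B\times(e+H^{-1}E)}u .$$

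Neither the size nor the shape of $E$ is prescribed, and the ellipsoids of different balls need not be related.

For a ball $B$ of radius $r$ put
$$M_B\phi=\frac{r^2}{\lambda(B)}\langle b,\phi\rangle,\qquad E_B=\{M_B\phi:\ \phi\in H_0^1(B),\ r[\nabla\phi]_B<1\}.$$
Let $E_B^+$ be the convex subset obtained from $\phi\ge0$. The set $E_B$ is a linear image of a Hilbert ball, hence a possibly degenerate ellipsoid. Its support function is
$$N_B(\xi)=r\,\lambda(B)^{-1/2}\,\|\xi\cdot b\|_{H^{-1}(B)} .$$

**Condition (D) in $B_0$.** $N_{B_0}$ is a norm, and there are $K\ge1$ and $0<\alpha\le1\le\beta$ such that
$$K^{-1}(r'/r)^\beta N_B\le N_{B'}\le K(r'/r)^\alpha N_B$$
for all balls $B'\subset B\subset B_0$, of radii $r'$ and $r$.

### Results

**Main Theorem.** *The following are equivalent.*

1. *Condition (D) holds in every ball, with uniform constants.*
2. *The model equation satisfies the Harnack inequality over every ball, with a uniform constant.*
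3. *For each $\Lambda$, all equations (1) with $a=0$ satisfy the Harnack inequality over every ball, with a uniform constant.*

This follows from two local statements.

**Theorem 1 (sufficiency).** *Assume (D) in a ball $B$ of radius $r$. Let $Q=B\times E_B$, and let $|\cdot|_B$ be the norm with unit ball $E_B$. Call $(e,\delta)$, with $\delta>0$,* admissible *if*
$$e+\delta E_B\subset E^+_{\frac12B}\cap\tfrac12E_B .$$
*There are $C,\gamma,\delta_0>0$, depending only on $n,m,[\lambda]_{A_2},\Lambda,K,\alpha,\beta$, such that the following hold.*

*(i) There is an admissible pair $(e,\delta_0)$.*

*(ii) Every solution in $Q$ is locally Hölder continuous, and on $\frac12B\times\frac12E_B$*
$$|u(x,y)|+\frac{|u(x,y)-u(x',y')|}{(|x-x'|/r+|y-y'|_B)^\gamma}\le C|Q|^{-1/2}\|u\|_{L^2(Q)} .$$

*(iii) For every admissible $(e,\delta)$ and every solution $u\ge0$ in $Q$,*
$$\sup_{\frac12B\times\frac\delta{16}E_B}u\le C_\delta\inf_{\frac12B\times(e+\frac\delta{16}E_B)}u ,$$
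*where $C_\delta$ depends also on $\delta$.*

**Theorem 2 (necessity).** *Suppose the model equation satisfies the Harnack inequality with constant $H$ over every ball in $100B_0$. Then (D) holds in $B_0$. Moreover, the ellipsoid $E$ used over a ball $B\subset B_0$ satisfies $C^{-1}E_B\subset E\subset CE_B$. All constants depend only on $n,[\lambda]_{A_2},H$.*

Thus the time scale of a mixed type equation is a negative Sobolev norm of $\mu$, which sees cancellation. In general it is not an average of $|\mu|$. For smooth $b$ and $\lambda=1$, condition (D) is locally equivalent to Hörmander's bracket condition. It also holds for certain nowhere differentiable fields, and for certain distributions (§7). We make no claim about continuity of bounded solutions when (D) fails.

**Borrowed ideas.** Lemma 1 is a paraproduct estimate, related to the form bounds of Maz'ya–Verbitsky [MV]. Recovering $y$-derivatives from moments in $x$ is an idea used in [AAMN]. The logarithmic transform goes back to Nash, Moser and Kruzhkov; for kinetic equations see [WZ, GI, DH]. We also use De Giorgi's iteration, the point selection argument of Landis and Krylov–Safonov, and a potential estimate in the manner of Kilpeläinen–Malý [KM].

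## 2. Preliminaries

We use the following standard properties of $A_2$ weights [FKS, HKM]:

- $\lambda(B')\ge c(r'/r)^{2n}\lambda(B)$ for $B'\subset B$.
- The Lebesgue mean of $|f|$ on $B$ is at most $C[f]_B$.
- $[f-f_B]_B\le Cr[\nabla f]_B$, and $[f]_B\le Cr[\nabla f]_B$ for $f\in H_0^1(B)$.
- Mollifications converge in $H^1_{loc}$.

Write $B_s\subset\mathbb R^n$ and $D_s\subset\mathbb R^m$ for the balls of radius $s$ about $0$, and $Q_s=B_s\times D_s$. The hypotheses and conclusions of Theorem 1 are invariant under translations and dilations in $x$, invertible linear maps in $y$, and multiplication of the equation by a positive constant. So in §§2–5 we **normalise**:
$$B=B_1,\qquad\lambda(B_1)=1,\qquad E_{B_1}=D_1 .$$
Each result then applies, after renormalising and translating in $y$, over every smaller ball. For $B'\subset B_1$ of radius $\rho$ and $\phi\in H^1_0(B')$, condition (D) gives
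$$K^{-1}\rho^\beta D_1\subset E_{B'}\subset K\rho^\alpha D_1,\qquad|\langle b,\phi\rangle|\le K\rho^{\alpha-1}\lambda(B')[\nabla\phi]_{B'} . \tag{2}$$

A *$\rho$-cover* of $B_s$ consists of at most $C\rho^{-n}$ balls $B^j$ of radius $\rho$, centred in $B_s$, whose doubles have bounded overlap. It comes with functions $\chi_j\in C_c^\infty(B^j)$ such that $0\le\chi_j\le1$, $|\nabla\chi_j|\le C/\rho$ and $\sum\chi_j=1$ on $B_s$.

**Lemma 1.** *For $s<1$, $f,g\in C_c^\infty(B_s)$ and $0<\rho\le1$,*
$$|\langle b,f^2\rangle|\le C_s\rho^\alpha\big(\|\nabla f\|^2+\rho^{-2}\|f\|^2\big),\qquad|\langle b,fg\rangle|\le C_s\|\nabla f\|\,\|\nabla g\| .$$

*Proof.* It suffices to treat $\rho\le(1-s)/3$. Let $f_\rho$ be the mollification of $f$ at scale $\rho$, and $h_\rho=f-f_\rho$. Take a $\rho$-cover of $B_{s+\rho}$, and put $p_j=[\nabla f]_{2B^j}$ and $q_j=[f]_{2B^j}$. On $B^j$, for $\sigma\in\{\rho,\rho/2\}$,
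$$|f_\sigma-f_{2B^j}|\le C\rho p_j,\qquad|\nabla f_\sigma|\le Cp_j,\qquad|f_\rho|+\rho|\nabla f_\rho|\le Cq_j .$$
In particular $[h_\sigma]_{B^j}+\rho[\nabla h_\sigma]_{B^j}\le C\rho p_j$. We have
$$h_\rho^2-h_{\rho/2}^2=(f_{\rho/2}-f_\rho)(h_\rho+h_{\rho/2}),\qquad f^2-h_\rho^2=f_\rho(2f-f_\rho).$$
The product rule therefore gives
$$[\nabla(\chi_j(h_\rho^2-h_{\rho/2}^2))]_{B^j}\le C\rho p_j^2,\qquad[\nabla(\chi_j(f^2-h_\rho^2))]_{B^j}\le C\rho(p_j^2+\rho^{-2}q_j^2).$$
Apply (2) and sum over $j$:
$$|\langle b,h_\rho^2-h_{\rho/2}^2\rangle|\le C\rho^\alpha\|\nabla f\|^2,\qquad|\langle b,f^2-h_\rho^2\rangle|\le C\rho^\alpha(\|\nabla f\|^2+\rho^{-2}\|f\|^2).$$
Sum the first estimate over the scales $2^{-i}\rho$, noting that $h_\sigma\to0$ in $C^1$. Together with the second estimate this proves the first claim. The second claim follows by the Poincaré inequality, polarisation and homogeneity. ∎

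So $\langle b,fg\rangle$ extends continuously to $f,g\in H^1_0(B_s)$. The extension agrees with the original pairing when one factor is Lipschitz.

**Lemma 2.** *(a) For $\phi\in C_c^\infty(B_{1/2})$ and $f\in H^1(B_{3/4})$,*
$$|\langle b,\phi f\rangle-f_{B_{3/4}}\langle b,\phi\rangle|\le C\|\nabla\phi\|\,\|\nabla f\|_{L^2(B_{3/4})}.$$
*(b) There are $\phi_1,\dots,\phi_m\in C_c^\infty(B_{1/2})$ with $\|\phi_i\|_\infty+\|\nabla\phi_i\|\le C$ such that $\langle b,\phi_i\rangle=\mathbf e_i$, the standard basis.*

*Proof.* For (a), apply Lemma 1 to $\phi$ and a cutoff of $f-f_{B_{3/4}}$.

For (b), by (2) there are $\psi_i\in C_c^\infty(B_{1/2})$ with $\|\nabla\psi_i\|\le C$ and $\langle b,\psi_i\rangle$ as close to $\mathbf e_i$ as we wish. For $\psi=\pm\psi_i$ and $k>0$,
$$(\psi-k)_+=(\psi-k)_+\min(\psi_+/k,1).$$
Lemma 1 gives $|\langle b,(\psi-k)_+\rangle|\le C/k$. Truncate $\psi_i$ at $\pm k$ for a large constant $k$, and mollify. The resulting moments form a matrix within $1/2$ of the identity, so suitable linear combinations give the $\phi_i$. ∎

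**Chain rule.** Let $u$ be a solution in $Q_1$. There are smooth $u_j\to u$ in $L^2_{loc}H^1_{loc}$ with $b\cdot\nabla_yu_j\to b\cdot\nabla_yu$ in $L^2_{loc}H^{-1}_{loc}$. To obtain them, first mollify in $y$, which commutes with $b\cdot\nabla_y$. Then mollify in $x$, using that multiplication by $b$ is continuous from $H^1_{loc}$ to $H^{-1}_{loc}$ by Lemma 1.

Let $\Phi\in C^2$ have bounded first and second derivatives. Pair $b\cdot\nabla_yu_j$ with $\Phi'(u_j)\varphi$ and pass to the limit. This shows that $w=\Phi(u)$ satisfies
$$b\cdot\nabla_yw=\operatorname{div}(\lambda A\nabla w)+\lambda a\cdot\nabla w-\lambda\Phi''(u)A\nabla u\cdot\nabla u \tag{3}$$
in distributions. Pairing instead with $\eta^2(u_j)_+$, where $\eta\in C_c^\infty(Q_1)$, gives for $v=u_+$
$$\iint\big(A\nabla v\cdot\nabla(\eta^2v)-\eta^2v\,a\cdot\nabla v\big)\,d\lambda\,dy=\int\langle b,v^2\eta\nabla_y\eta\rangle\,dy . \tag{4}$$

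## 3. An averaging lemma

The next lemma transfers regularity from $x$ to $y$ without differentiating $b$. Put $p=1+1/m$.

**Lemma 3.** *Let $f\in L^2(\mathbb R^m;H_0^1(B_{9/10}))$ and $S\in L^1(\mathbb R^m)$. Suppose that $\|f(\cdot,y)\|\le S(y)$ and*
$$|\operatorname{div}_y\langle b,\phi f\rangle|\le(\|\phi\|_\infty+\|\nabla\phi\|)\,S\qquad\text{for all }\phi\in C_c^\infty(B_1).$$
*Then for each $0<\rho\le1/50$ we can write $f=f_1+f_2$, where:*

*(a) $\|f_1\|_2\le C\rho\|\nabla f\|_2$;*

*(b) $|f_2(x,y)|\le(\Psi*S)(y)$ for a kernel with $\|\Psi\|_1+\|\Psi\|_p\le C\rho^{-C}$;*

*(c) $\int|f_2(x,y+h)-f_2(x,y)|\,dy\le C\rho^{-C}|h|^{1/2}\|S\|_1$ for all $x,h$.*

*Proof.* Take a $\rho$-cover of $B_{9/10}$ and fix $j$. Write $E_{2B^j}=TD_1$. By (2), $|T^{-1}|\le C\rho^{-\beta}$. Let $\bar f(y)$ be the $\lambda$-mean of $f(\cdot,y)$ on $\frac32B^j$. Lemma 2, applied over $2B^j$, provides $\phi_i\in C_c^\infty(B^j)$ with $\|\phi_i\|_\infty+\rho[\nabla\phi_i]_{B^j}\le C$ and
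$$T^{-1}M_{2B^j}(\phi_if)=\bar f\,\mathbf e_i+R_i,\qquad|R_i(y)|\le C\rho[\nabla f(\cdot,y)]_{2B^j}.$$

Pass to the coordinates $\tilde y=T^{-1}y$ and take the divergence of this identity:
$$\partial_{\tilde y_i}\bar f=\sigma_i-\operatorname{div}_{\tilde y}R_i,\qquad\sigma_i:=\operatorname{div}_yM_{2B^j}(\phi_if).$$
By hypothesis $|\bar f|+|\sigma_i|\le C\rho^{-C}S$. Let $J$ be the kernel of $(1-\Delta_{\tilde y})^{-1}$. With convolutions in $\tilde y$,
$$\bar f=g_j+\sum_i(1-\Delta_{\tilde y})^{-1}\partial_{\tilde y_i}\operatorname{div}_{\tilde y}R_i,\qquad g_j:=J*\bar f-\sum_i\partial_iJ*\sigma_i .$$
Plancherel's theorem gives $\|\bar f-g_j\|_{L^2(dy)}\le C\sum_i\|R_i\|_{L^2(dy)}$. The constant does not depend on $T$, since the Jacobian appears on both sides.

Set $f_2=\sum_j\chi_j(x)g_j(y)$, so that $f_1=\sum_j\chi_j(f-g_j)$. The last estimate, the Poincaré inequality and bounded overlap give (a).

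The kernels $J$ and $\partial_iJ$ lie in $L^1\cap L^p$, and their $L^1$ modulus of continuity is at most $C|h|^{1/2}$. Returning to the variable $y$ multiplies these bounds by at most $C\rho^{-C}$. Summing over $i$ and $j$ gives (b) and (c). ∎

We apply the lemma to $f=\eta w$, with $w=\Phi(u)$ as in (3). Here $\eta=\chi(x)\zeta(y)$ is a cutoff supported in $Q_t$, $t\le9/10$, and $|\nabla\chi|,|\nabla_y\zeta|\le L$ with $L\ge1$. By (3),
$$\operatorname{div}_y\langle b,\phi f\rangle=\langle b,\phi\chi w\rangle\cdot\nabla_y\zeta-\int\Big(A\nabla w\cdot\nabla(\phi\eta)-\phi\eta\,a\cdot\nabla w+\phi\eta\,\Phi''(u)A\nabla u\cdot\nabla u\Big)d\lambda .$$
Lemma 1 bounds the first term. Hence the hypotheses of Lemma 3 hold with
$$S(y)=CL^2\,\mathbf 1_{D_t}(y)\Big(\|w(\cdot,y)\|_{H^1(B_t)}+\int_{B_t}|\Phi''(u)||\nabla u|^2d\lambda\Big). \tag{5}$$

## 4. Local boundedness

**Proposition 4.** *Let $u$ be a solution in $Q_1$, and let $V\subset V'\subset Q_1$ be open sets with $\operatorname{dist}(V,\partial V')\ge d>0$. Then $\sup_Vu\le C_d\|u_+\|_{L^2(V')}$.*

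*Proof.* Let $\frac12\le s<t\le\frac9{10}$ and $v=u_+$. Take cutoffs $\chi(x),\zeta(y)$ between the radii $s$ and $t$, with gradients bounded by $L=2/(t-s)$.

*Step 1: energy.* By Lemma 1 there is an integer $l$ such that, for $0<\varepsilon\le1$,
$$|\langle b,(\chi v)^2\rangle|\le\varepsilon\|\nabla(\chi v)\|^2+C\varepsilon^{-l}\|\chi v\|^2 .$$
Take $\eta=\chi\zeta^{l+1}$ in (4). Its right side is at most $CL\int\zeta^{2l+1}|\langle b,(\chi v)^2\rangle|\,dy$. For each $y$ with $\zeta(y)>0$, choose $\varepsilon=c\zeta(y)/L$ with $c$ small. The gradient term is then absorbed on the left, and we obtain
$$\|\nabla v\|_{L^2(Q_s)}\le CL^C\|v\|_{L^2(Q_t)} . \tag{6}$$

*Step 2: gain of integrability.* Fix a smooth nondecreasing $\Phi_0$, equal to $0$ on $(-\infty,\frac12]$ and to $1$ on $[1,\infty)$. For $k>0$ let
$$f=\chi\zeta\,\Phi_0(u/k),\qquad Y(y)=k^{-2}\|v(\cdot,y)\|^2_{H^1(B_t)}\mathbf 1_{D_t}(y).$$
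Then $\|\nabla f\|_2^2\le CL^2\|Y\|_1$. By (5), for $0<\varepsilon\le1$,
$$S\le CL^2(\sqrt Y+Y)\le CL^2(\varepsilon+2Y/\varepsilon).$$
Apply Lemma 3 and choose $\varepsilon=c\rho^CL^{-2}$, so that
$$|f_2|\le\tfrac14+CL^4\rho^{-C}\,\Psi*Y .$$
On $\{u\ge k\}\cap Q_s$ we have $f=1$. There, either $|f_1|\ge\frac12$ or the last term is at least $\frac14$. The inequalities of Chebyshev and Young give
$$|\{u\ge k\}\cap Q_s|\le CL^C\big(\rho^2\|Y\|_1+\rho^{-C}\|Y\|_1^p\big).$$
If $\|Y\|_1\le1$, let $50\rho$ be a small fixed positive power of $\|Y\|_1$. The measure is then at most $CL^C\|Y\|_1^{1+\gamma_1}$ for some $\gamma_1>0$. This bound is trivial if $\|Y\|_1>1$.

As $k$ is arbitrary, we have a weak $L^{2+2\gamma_1}$ estimate for $v$. Put $q=2+\gamma_1$. Combining with (6), through an intermediate radius, gives
$$\|u_+\|_{L^q(Q_s)}\le C(t-s)^{-C}\|u_+\|_{L^2(Q_t)} . \tag{7}$$

*Step 3: iteration.* Let $k_j=1-2^{-j}$, $s_j=\frac12+\frac25 2^{-j}$ and $U_j=\|(u-k_j)_+\|_{L^2(Q_{s_j})}$. Apply (7) to $u-k_j$. The inequalities of Hölder and Chebyshev give $U_{j+1}\le C^{j+1}U_j^{2-2/q}$. Since $q>2$, $U_j\to0$ whenever $U_0\le c$. By homogeneity, $\sup_{Q_{1/2}}u\le C\|u_+\|_{L^2(Q_1)}$.

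Finally apply this in the cylinders $B(x,\rho)\times(y+E_{B(x,\rho)})$ with $(x,y)\in V$. By (2), for $\rho=cd^{1/\alpha}$ they lie in $V'$ and have measure at least $c_d$. ∎

## 5. Proof of Theorem 1

**Proof of (i).** The convex set $\mathcal C=(2K)^{-1}E^+_{B_{1/2}}$ lies in $E^+_{B_{1/2}}\cap D_{1/2}$. Splitting $\phi=\phi_+-\phi_-$ shows that $\mathcal C-\mathcal C\supset(2K)^{-1}E_{B_{1/2}}$. By (2) there are $p_i,q_i\in\mathcal C$ with $p_i-q_i=c\,\mathbf e_i$. Hence $\mathcal C$ contains $\frac1m\sum_i[q_i,p_i]$, which is a cube of side $c/m$. ∎

**Lemma 5 (growth lemma).** *Let $(e,\delta)$ be admissible and $\theta>0$. If $u\ge0$ is a solution in $Q_1$ and*
$$|\{u\ge1\}\cap(B_{3/4}\times D_{\delta/4})|\ge\theta,$$
*then $u\ge c_{\theta,\delta}>0$ on $B_{1/2}\times(e+D_{\delta/8})$.*

*Proof.* Let $\ell\ge3$ and $\varepsilon=\exp(-\ell)$. Put $w=\Phi(u)$, where
$$\Phi(\tau)=-\ell^{-1}\log\big(1-(1-\varepsilon)(1-\tau)_+^3\big),\qquad\tau\ge0 .$$
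Then $0\le\Phi\le1$, $\Phi=0$ on $[1,\infty)$, and $\Phi\ge\frac12$ on $[0,\varepsilon]$. The argument of the logarithm is concave, so $\Phi''\ge\ell\,\Phi'^2$.

*Step 1: $w$ is almost independent of $x$.* Test (3) with $\eta^2$, where $\eta=\chi(x)\zeta(y)$ is a fixed cutoff equal to $1$ on $Q_{9/10}$. By the normalisation,
$$|\langle b,\chi^2w\rangle|\le\|\nabla(\chi^2w)\|\le C+\|\chi\nabla w\|.$$
Hence
$$\ell\|\eta\nabla w\|_2^2\le\iint\eta^2\Phi''(u)|\nabla u|^2\le C+C\|\eta\nabla w\|_2 .$$
It follows that, with $C$ independent of $\ell$,
$$\iint_{Q_{9/10}}\Phi''(u)|\nabla u|^2\le C,\qquad\|\nabla w\|_{L^2(Q_{9/10})}\le C\ell^{-1/2}. \tag{8}$$

*Step 2: regularity in $y$, uniformly in $\ell$.* Let $\bar w(y)=w(\cdot,y)_{B_{3/4}}$. Apply Lemma 3 to a cutoff $f$ of $w$ that equals $w$ on $Q_{4/5}$. By (5) and (8), $\|S\|_1+\|\nabla f\|_2\le C$. So for $|h|\le1/20$,
$$\int_{D_{3/4}}|\bar w(y+h)-\bar w(y)|\,dy\le C\inf_{\rho\le1/50}\big(\rho+\rho^{-C}|h|^{1/2}\big)\le C|h|^{\gamma_2}$$
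with $\gamma_2>0$. Let $W\ge0$ be the mollification of $\bar w$ at scale $\sigma\le1/20$. Using also the Poincaré inequality and (8), we get
$$\|w-W\|_{L^1(Q_{3/4})}\le\omega:=C(\sigma^{\gamma_2}+\ell^{-1/2}).$$
Since $w=0$ where $u\ge1$, the hypothesis yields $y_0\in D_{\delta/4}$ with $W(y_0)\le\omega/\theta$.

*Step 3: $W$ is almost nonincreasing in the directions of $E^+_{B_{1/2}}$.* Let $0\le\phi\in C_c^\infty(B_{1/2})$ and $G(y)=\|\nabla w(\cdot,y)\|_{L^2(B_{3/4})}$. From (3) with $\Phi''\ge0$, and from Lemma 2(a),
$$\operatorname{div}_y\langle b,\phi w\rangle\le C\|\nabla\phi\|G,\qquad|\langle b,\phi w\rangle-\bar w\langle b,\phi\rangle|\le C\|\nabla\phi\|G .$$
Mollify in $y$ and use (8). On $D_{3/4}$ this gives
$$\langle b,\phi\rangle\cdot\nabla_yW\le C\sigma^{-m-1}\ell^{-1/2}\|\nabla\phi\|.$$
By density, $h\cdot\nabla_yW\le C\sigma^{-m-1}\ell^{-1/2}$ for every $h\in E^+_{B_{1/2}}$.

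If $y\in e+D_{\delta/4}$, then $y-y_0\in e+D_\delta\subset E^+_{B_{1/2}}$, and the segment $[y_0,y]$ lies in $D_{1/2}$. Therefore
$$W(y)\le\omega/\theta+C\sigma^{-m-1}\ell^{-1/2}.$$

*Step 4: conclusion.* Let $V'=B_{3/4}\times(e+D_{\delta/4})$. Steps 2 and 3 give
$$|\{u<\varepsilon\}\cap V'|\le2\|w\|_{L^1(V')}\le C\big(\omega+\omega/\theta+\sigma^{-m-1}\ell^{-1/2}\big).$$
This is as small as we wish if we choose first $\sigma$ and then $\ell$. Apply Proposition 4 to the solution $\varepsilon-u$. On $B_{1/2}\times(e+D_{\delta/8})$ we obtain
$$\varepsilon-u\le C_\delta\,\varepsilon\,|\{u<\varepsilon\}\cap V'|^{1/2}\le\varepsilon/2 .\qquad∎$$

**Proof of (ii).** For $z=(x,y)$ put $Q(z,\rho)=B(x,\rho)\times(y+2E_{B(x,\rho)})$. By (2), this set contains the Euclidean ball about $z$ of radius $c\rho^\beta$, and lies in the one of radius $C_1\rho^\alpha$. Fix $\kappa\le\frac12$ with $2K\kappa^\alpha\le\delta_0/8$. By (D),
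$$Q(z,\rho')\subset B(x,\rho/2)\times\big(y+\tfrac{\delta_0}8E_{B(x,\rho)}\big)\qquad\text{for }\rho'\le\kappa\rho . \tag{9}$$

Suppose $Q(z,\rho)\Subset Q_1$, and let $(e',\delta_0)$ be admissible for $B(x,\rho)$. We use Lemma 5 in the cylinder $B(x,\rho)\times(y-e'+E_{B(x,\rho)})\subset Q(z,\rho)$. Consider $u-\inf u$ and $\sup u-u$, with extrema taken over $Q(z,\rho)$. One of them is at least $\frac12\operatorname{osc}u$ on half of the set appearing in the hypothesis of the lemma. By (9),
$$\operatorname*{osc}_{Q(z,\kappa\rho)}u\le(1-c_1)\operatorname*{osc}_{Q(z,\rho)}u . \tag{10}$$
Iterating (10) and using Proposition 4 for $\pm u$ proves (ii). ∎

**Proof of (iii).** Let $U=B_{5/8}\times D_{\delta/8}$ and $u_*=\inf_{B_{1/2}\times(e+D_{\delta/8})}u$.

The set $Q(z,\kappa^2\rho)$ fills a fixed fraction of $Q(z,\rho)$. So Lemma 5 and (9) give $c_0\in(0,1)$ such that, whenever $Q(z,\rho)\subset Q_1$,
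$$u\ge k\text{ on }Q(z,\kappa^2\rho)\quad\Longrightarrow\quad u\ge c_0k\text{ on }Q(z+(0,e'),\kappa\rho). \tag{11}$$
Here $e'$ is as above, so $|e'|\le K\rho^\alpha$.

Let $\rho_j=\kappa^j\rho_0$, with $\rho_0$ small depending on $\delta$. We claim that for $z\in U$ and $j\ge1$,
$$u\ge k\text{ on }Q(z,\rho_j)\quad\Longrightarrow\quad u_*\ge c_\delta\,c_0^jk . \tag{12}$$
Indeed, apply (11) with $\rho=\rho_{j-2},\dots,\rho_0$. The centre moves by at most $C\rho_0^\alpha$ in total, so all cylinders stay in $B_{3/4}\times D_{\delta/4}$. We reach $u\ge c_0^{j-1}k$ on some $Q(z',\rho_1)$. Lemma 5 in $Q_1$ then gives (12).

Define $\nu>0$ by $c_0=\kappa^{\alpha\nu}$, and let $d(z)=\operatorname{dist}(z,\partial U)$. Let $z_0\in U$ maximise the continuous function $d^\nu u$ on $\overline U$. Let $j\ge0$ be the least integer with $C_1\rho_j^\alpha\le d(z_0)/2$. Then $c_0^j\ge c\,d(z_0)^\nu$, and by maximality $0\le u\le2^\nu u(z_0)$ on $Q(z_0,\rho_j)$.

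Fix $i$ with $2^\nu(1-c_1)^i\le\frac12$. By (10), $u\ge u(z_0)/2$ on $Q(z_0,\rho_{j+i})$. Now (12) gives $u_*\ge c_\delta\max(d^\nu u)$. Since $d\ge\delta/16$ on $B_{1/2}\times D_{\delta/16}$, this proves (iii). ∎

## 6. Proof of Theorem 2

In this section (D) is not assumed, and constants depend only on $n,[\lambda]_{A_2},H$.

Fix $\xi\ne0$. Put $\mu=\xi\cdot b$, $N(B)=N_B(\xi)$ and $\Delta_\lambda=\operatorname{div}(\lambda\nabla\,\cdot)$. Let $\tau_B=\sup_{y\in E}\xi\cdot y>0$, where $E$ is the ellipsoid used over $B$. By considering solutions that depend on $y$ only through $t=\xi\cdot y$, we see that
$$\mu\,\partial_tu=\Delta_\lambda u \tag{13}$$
satisfies the Harnack inequality over $B$, with the interval $(-\tau_B,\tau_B)$. In the proofs of Lemmas 6 and 7 we normalise $B=B_1$, $\lambda(B_1)=1$ and $\tau_B=1$, and write $I=(-1,1)$.

**Elliptic facts.** We use the weak Harnack inequality [HKM, Theorem 3.59]. There is $\varepsilon_0\in(0,1)$ such that, if $h\ge0$ and $\Delta_\lambda h\le0$ in a ball $2B'$, then
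$$\big((h^{1+\varepsilon_0})_{B'}\big)^{1/(1+\varepsilon_0)}\le C\inf_{B'}h . \tag{14}$$

For balls $B''\Subset B'$, the *potential of $B''$ in $B'$* is the function $P\in H_0^1(B')$ of least energy with $P=1$ on $B''$. It satisfies $0\le P\le1$. In $B'$, the distribution $\sigma=-\Delta_\lambda P$ is a nonnegative measure supported on $\partial B''$. Extending $P$ by zero, $1-P$ is a supersolution outside $\overline{B''}$.

In the fixed configurations below, $\|\nabla P\|\le C$. Applying (14) along chains of balls, we also have $P\ge c$ in $B'$ away from $\partial B'$, and $1-P\ge c$ away from $B''$.

**Construction of solutions.** By the Hahn–Banach theorem, $\lambda\,C_c^\infty(B_2)$ is dense in $H^{-1}(B_2)$. Choose $\mu_k$ in this space with $\mu_k\to\mu$, and set
$$L_k=\mu_k\partial_t-\Delta_\lambda-k^{-1}\lambda\,\partial_t^2 .$$
Let $O$ be $B_1$ or $B_2$, let $0\le\sigma\in H^{-1}(O)$, and let $0\le\vartheta\in L^2(I)$.

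The first-order term is skew on $H^1_0(O\times I)$. So the Lax–Milgram theorem gives $v_k\in H_0^1(O\times I)$ with $L_kv_k=\sigma\vartheta$. Testing with positive parts gives the comparison principle for $L_k$; in particular $v_k\ge0$. Also
$$\|\nabla v_k\|_2\le\|\sigma\|_{H^{-1}(O)}\|\vartheta\|_2 .$$
A subsequence converges weakly in $L^2(I;H^1_0(O))$ to some $v\ge0$. Since $\mu_k$ converges strongly, $\mu\,\partial_tv-\Delta_\lambda v=\sigma\vartheta$.

**Lemma 6.** *Let $B=B(x,r)\subset100B_0$, and let $B'=B(x',\frac3{10}r)$ with $|x-x'|=\frac34r$. Then $\tau_B\le CN(B')$.*

*Proof.* Fix balls $B'',B'''$ of radius $1/100$ with $2B''\subset B'\setminus B_1$ and $2B'''\subset B'\cap B_{1/2}$. Let $P$ be the potential of $B''$ in $B'$, with measure $\sigma$. Then $P\ge c_2$ on $B'''$, and $\|\sigma\|_{H^{-1}(B_2)}\le C$.

For $\varepsilon<1/H$ take $\vartheta\in C_c^\infty(-2\varepsilon,2\varepsilon)$ with $0\le\vartheta\le1$ and $\vartheta=1$ on $(-\varepsilon,\varepsilon)$. Construct $v_k$ and $v$ with $O=B_2$.

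The function $v$ solves (13) in $B_1\times I$, and $\|v\|_2\le C\sqrt\varepsilon$. By the Harnack inequality, $v\le C\sqrt\varepsilon$ on $B_{1/2}\times(-\varepsilon,\varepsilon)$. Fix $\varepsilon$ so that this bound is at most $c_2/2$. Then $P\vartheta-v\ge c_2/2$ on $B'''\times(-\varepsilon,\varepsilon)$.

Put $w_k=(P\vartheta-v_k)_+$. Since $0\le w_k\le P\vartheta\le1$, we have $w_k\in H_0^1(B'\times I)$. Weak lower semicontinuity and the Poincaré inequality give $\liminf\|\nabla w_k\|_2\ge c$.

On the other hand, in $B'\times I$,
$$L_k(P\vartheta-v_k)=\mu_kP\vartheta'-k^{-1}\lambda P\vartheta''.$$
Test with $w_k$, and use $\|\nabla(Pw_k)\|_2\le C+\|\nabla w_k\|_2$:
$$\|\nabla w_k\|_2^2\le C\|\mu_k\|_{H^{-1}(B')}\big(1+\|\nabla w_k\|_2\big)+C/k .$$
Letting $k\to\infty$ gives $\|\mu\|_{H^{-1}(B')}\ge c$. ∎

**Lemma 7.** *For $B\subset100B_0$,*
$$N(\tfrac25B)^2+\sum_{j\ge5}N(2^{-j}B)^2\le C\tau_B^2 .$$

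*Proof.* Let $P$ be the potential of $B_{2/5}$ in $B_1$, with measure $\sigma$. Construct $v_k$ and $v$ with $O=B_1$ and $\vartheta=1$. By comparison, $0\le v_k\le P\le1$.

*Step 1: a lower bound.* The function $u=v+1-P\ge0$ solves (13), and $u\ge1-P\ge c$ on $(B_{1/2}\setminus B_{9/20})\times I$. By the Harnack inequality, $u\ge c$ on $B_{1/2}$ during a time interval of length $2/H$. Since $u=v$ over $B_{2/5}$,
$$c\le V:=\int_Iv\,dt\le2\qquad\text{on }B_{2/5}. \tag{15}$$

*Step 2: two inequalities.* Put $g=(\int_I|\nabla v|^2dt)^{1/2}$, and let $0\le\psi\in C_c^\infty(B_{2/5})$. In $B_{2/5}\times I$ we have $L_kv_k=0$.

Test with $(1\pm t)\psi\min(v_k/\varepsilon,1)$. Discard the nonnegative term in which the last factor is differentiated, and let $\varepsilon\to0$. The derivatives of $v_k$ vanish almost everywhere on $\{v_k=0\}$, and $v_k=0$ at $t=\pm1$. Hence
$$\mp\Big\langle\mu_k,\psi\int_Iv_k\,dt\Big\rangle+\iint(1\pm t)\nabla v_k\cdot\nabla\psi\,d\lambda\,dt\le0 .$$
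In the limit,
$$|\langle\mu,V\psi\rangle|\le C\int g|\nabla\psi|\,d\lambda . \tag{16}$$

Next test with $v_k\psi$. The functions $\frac12\int_Iv_k^2\,dt$ are bounded in $H^1(B_1)$ and take values in $[0,1]$. Let $W$ be a weak limit along a subsequence. Lower semicontinuity gives
$$\int g^2\psi\,d\lambda\le-\int\nabla W\cdot\nabla\psi\,d\lambda . \tag{17}$$
By approximation, (16) and (17) hold for all bounded $0\le\psi\in H_0^1(B_{2/5})$.

*Step 3: a bound for $\mu$.* Put $G^2=g^2+|\nabla W|^2$, so that $\|G\|\le C$. For $0\le\phi\in C_c^\infty(B_{2/5})$, take $\psi=\phi/V$ in (16). Using (15), $|\nabla V|\le Cg$ and (17), we get
$$|\langle\mu,\phi\rangle|\le C\int\big(g|\nabla\phi|+g^2\phi\big)\,d\lambda\le C\int G|\nabla\phi|\,d\lambda .$$
By density and splitting into positive and negative parts, the bound by the last integral holds for all $\phi\in H^1_0(B_{2/5})$. So
$$N(B_\rho)\le C\rho[G]_{B_\rho}\qquad\text{for }\rho\le\tfrac25 . \tag{18}$$
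In particular $N(B_{2/5})\le C$.

*Step 4: summing over scales.* Let $Z=W+\frac12W^2\in[0,\frac32]$. Applying (17) to $(1+W)\psi$ gives $\Delta_\lambda Z\ge\lambda G^2$ in $B_{2/5}$. Put $\omega(\rho)=\sup_{B_\rho}Z$. For $\rho\le1/20$ and $\varepsilon>0$, the function $h=\omega(8\rho)-Z+\varepsilon$ is positive in $B_{8\rho}$ and satisfies $-\Delta_\lambda h\ge\lambda G^2$ there.

Testing with $h^{-\varepsilon_0}$ times a squared cutoff gives
$$\int_{B_{2\rho}}h^{-1-\varepsilon_0}|\nabla h|^2\,d\lambda\le C\rho^{-2}\int_{B_{4\rho}}h^{1-\varepsilon_0}\,d\lambda .$$
Now test with a cutoff, and use the Cauchy–Schwarz inequality and (14):
$$\int_{B_\rho}G^2d\lambda\le\frac C\rho\int_{B_{2\rho}}|\nabla h|\,d\lambda\le\frac C{\rho^2}\Big(\int_{B_{4\rho}}h^{1-\varepsilon_0}d\lambda\int_{B_{4\rho}}h^{1+\varepsilon_0}d\lambda\Big)^{1/2}\le\frac{C\lambda(B_\rho)}{\rho^2}\inf_{B_{4\rho}}h .$$
Let $\varepsilon\to0$. By (18), $N(B_\rho)^2\le C(\omega(8\rho)-\omega(4\rho))$. The sum over $\rho=2^{-j}$, $j\ge5$, telescopes. ∎

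**End of the proof.** Directly from the definition,
$$N(B')\le CN(B)\quad\text{if }B'\subset B\text{ have comparable radii}. \tag{19}$$
Lemmas 6 and 7, applied to $B(x,\frac52s)$, give
$$N(B(x,s))\le CN(B(x',\tfrac34s))\qquad\text{whenever }|x-x'|=\tfrac{15}8s . \tag{20}$$

Let $x\in B_0$, and let $s$ be at most four times the radius of $B_0$. Put $x_0=x$ and $s_k=(\frac34)^ks$. Obtain $x_{k+1}$ from $x_k$ by a step of length $\frac{15}8s_k$ towards $x$, in any direction if $x_k=x$. By induction $|x_k-x|\le\frac52s_k$. Hence $B(x_7,s_7)\subset B(x,s/2)$. Now (20) and (19) give the doubling property
$$N(B(x,s))\le CN(B(x,s/2)).$$

Doubling, (19) and the two lemmas show that $\tau_B\simeq N(B)$ for balls centred in $B_0$ and no larger than $B_0$. For such balls, Lemma 7 and (19) yield
$$\Sigma(s):=\sum_{j\ge0}N(B(x,2^{-j}s))^2\le CN(B(x,s))^2=C\big(\Sigma(s)-\Sigma(s/2)\big).$$
So $\Sigma(s/2)\le(1-1/C)\Sigma(s)$, and $N(B(x,2^{-j}s))\le C2^{-\alpha j}N(B(x,s))$ for some $\alpha>0$.

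This proves both inequalities in (D) for concentric balls. If $B(x',r')\subset B(x,r)$, then $N(B(x',r))\simeq N(B(x,r))$ by doubling and (19), which gives the general case.

The constants do not depend on $\xi$. Thus $N_B$ is comparable to the support function of $E$, and in particular is a norm. Theorem 2, and with it the Main Theorem, is proved. ∎

## 7. Applications and counterexamples

### 7.1 Forward–backward equations

**Corollary 8.** *Let $m=1$. Suppose that $|\mu|$ is a doubling weight and that, for some $q>2$,*
$$\frac{r'}r\Big(\frac{|\mu|(B')}{|\mu|(B)}\Big)^{1/q}\le C\Big(\frac{\lambda(B')}{\lambda(B)}\Big)^{1/2}\qquad\text{for all balls }B'\subset B. \tag{21}$$
*Suppose that, for a fixed $\kappa_0>0$, each ball $B\subset B_0$ contains a ball of radius $\kappa_0r$ on which $\mu$ has constant sign. Then (D) holds in $B_0$, with*
$$N_B(1)\simeq T(B):=r^2|\mu|(B)/\lambda(B).$$
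*If $\frac12B$ contains such balls of both signs, then $e=0$ is admissible. That is, the Harnack inequality over $B$ holds with no waiting time.*

*Proof.* By Chanillo–Wheeden [CW], the hypotheses imply
$$\Big(|\mu|(B)^{-1}\int|\phi|^q|\mu|\,dx\Big)^{1/q}\le Cr[\nabla\phi]_B\qquad\text{for }\phi\in C_c^\infty(B).$$
So $N_B(1)\le CT(B)$. A nonnegative bump on a ball of constant sign gives the reverse inequality. Two such bumps, on balls of opposite signs, give $E^+_{\frac12B}\supset(-cT(B),cT(B))$.

By (21), $T(B')/T(B)\le C(|\mu|(B')/|\mu|(B))^{1-2/q}$. Doubling weights are reverse doubling, so this is at most $C(r'/r)^\alpha$. The lower bound in (D) follows from doubling. ∎

Condition (21) is hypothesis (H.2) of [P1]. The sign condition holds whenever the interface lies in finitely many Lipschitz hypersurfaces. This includes the cusp $|x_2|<e^{-1/x_1}$, $x_1>0$, which [P1, §8] excludes. So (H.4) is not necessary for Hölder continuity.

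### 7.2 Transport of finite type

**Corollary 9.** *Let $b=\lambda\mathbf b$ with $\mathbf b\in C^k$. If the derivatives of $\mathbf b$ of orders $0,\dots,k$ at $x_0$ span $\mathbb R^m$, then (D) holds near $x_0$. Conversely, if $\mathbf b\in C^\infty$ and (D) holds near $x_0$, then this spanning condition holds for some $k$.*

*Proof.* Let $f=\xi\cdot\mathbf b$ with $|\xi|=1$. For $x$ near $x_0$ and $r\le1$,
$$F(x,r):=\sum_{j\le k}r^j|D^jf(x)|\ge cr^k .$$
On $B=B(x,r)$, $f$ differs from its Taylor polynomial by $o(r^k)$, uniformly in $x$ and $\xi$. By equivalence of norms on polynomials, for small $r$ we have $\sup_B|f|\simeq F(x,r)$, and one of $\pm f$ exceeds $cF(x,r)$ on a ball of radius $cr$ in $B$.

The Poincaré inequality and a bump function now give $N_B(\xi)\simeq r^2\sup_B|f|\simeq r^2F(x,r)$. This implies (D).

If the spanning condition fails for all $k$, then some $f$ vanishes to infinite order at $x_0$. This contradicts the lower bound in (D). ∎

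The spanning condition is Hörmander's condition for the fields $\partial_{x_i}$ and $\mathbf b\cdot\nabla_y$. Zhu's hypothesis for Hölder continuity is a special case of $k=1$, and we obtain the Harnack inequality there as well. The corollary also covers degenerate velocities such as $\mathbf c(x)=x^2$, $\sin x$ and $(x,x^2,\dots,x^d)$.

### 7.3 Coefficients with no smoothness

Let $n=1$, $\lambda=1$ and $W_s(x)=\sum_{j\ge0}2^{-js}\cos(2^jx)$. Condition (D) holds in $B_1$ in both of the following cases:

- $b=(1,W_s)$ with $0<s<1$. The transport velocity is nowhere differentiable.
- $\mu=W_s$ with $-1<s<0$. The coefficient is the derivative of a Weierstrass function, and there is no interface to speak of.

To check this, let $B=B(x_0,r)$, and split the series at $2^jr=1$.

Suppose first $s<0$. The low-frequency part has $i$-th derivative $O(r^{s-i})$. The high-frequency part is the derivative of a function of size $O(r^{1+s})$. Hence $N_B(1)\le Cr^{2+s}$.

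For the reverse bound, test against $\psi((x-x_0)/r)\cos(2^kx)$. Here $\psi\ge0$ is a fixed bump, and $2^kr\in[L,2L)$ for a large constant $L$. The $k$-th term contributes at least $cr^{1+s}L^{-s}$. After two integrations by parts, all other terms together contribute $O(r^{1+s}L^{-s-1})$. So $N_B(1)\simeq r^{2+s}$.

For $s>0$, let $f=\xi_1+\xi_2W_s$. If $|f(x_0)|$ exceeds a large multiple of $|\xi_2|r^s$, test with a bump. Otherwise the low-frequency part of $f$ has $i$-th derivative $O(|\xi_2|r^{s-i})$ on $B$, and the oscillating test applies. Thus
$$N_B(\xi)\simeq r^2\big(|f(x_0)|+|\xi_2|r^s\big)\simeq r^2\sup_B|f|,$$
which gives (D).

### 7.4 Two counterexamples

Let $n=1$, $\lambda=1$, and let $\mu$ take values in $\{0,\pm1\}$. Under (H.4) and (H.5), Theorem 7.1(i) of [P1] asserts that nonnegative solutions in a large fixed cylinder satisfy
$$u(0,0)\le c\inf_{B_1\cap\{\mu>0\}}u(\cdot,1)\qquad\text{if }0\in\overline{\{\mu>0\}}, \tag{22}$$
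with $c$ depending only on the structural constants. This fails in two different ways.

**Cancellation.** Let $\mu=\operatorname{sgn}\sin(x/\varepsilon)$. The hypotheses of [P1] hold with constants independent of $\varepsilon$. For $k>0$, let $\phi_\varepsilon$ solve
$$\phi''=-k\mu\phi,\qquad\phi(0)=1,\quad\phi'(0)=0 .$$
Since $\mu\rightharpoonup0$, we have $\phi_\varepsilon\to1$ locally uniformly as $\varepsilon\to0$. The solution $e^{-kt}\phi_\varepsilon(x)$ is therefore positive on any fixed cylinder for small $\varepsilon$. So (22) would force $c\ge e^k$ for every $k$.

Here $N_B(1)\simeq r\min(r,\varepsilon)$. On this time scale Theorem 1 does give a Harnack inequality, uniformly in $\varepsilon$.

**An elliptic region.** Let $\mu=\mathbf 1_{\{x>0\}}$, let $\Gamma$ be the heat kernel, and let $0\le g\in C_c^\infty(-\varepsilon,0)$ have integral $1$. Then
$$u(x,t)=\int_{-\infty}^t\Gamma(x_+,t-s)g(s)\,ds+\tfrac12x_-\,g(t)$$
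is a nonnegative solution, because both one-sided $x$-derivatives at $x=0$ equal $-g(t)/2$. We have $u(0,0)\ge(4\pi\varepsilon)^{-1/2}$, while $u(x,1)\le1$ for $x>0$. So (22) fails for this fixed $\mu$. By Theorem 2, an open elliptic region is incompatible with the Harnack inequality of §1.

The argument in [P1] relies on the last lemma of its Section 2. That lemma fails for a small constant sequence $y_h\equiv y_0$, with $\epsilon_h=y_0^{1-\alpha}c^{-1}b^{-h}$ in the notation used there. The present paper uses no result of [P1].
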